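\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\DeclareMathOperator{\ord}{ord}

\title{The Erd\H{o}s--Szemer\'edi problem on subset sums and subset products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A set of $n$ numbers may have few subset sums or few subset products, but not
both. Let $g(n)$ be the minimum, over all sets of $n$ positive integers, of the
number of subset sums plus the number of subset products. The problem of
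estimating $g(n)$ goes back to Erd\H{o}s and Szemer\'edi, and Chang determined
$\log g(n)$ up to a constant factor. We determine it asymptotically, and in
fact show that
$$
\log g(n)=\frac{(\log n)^2}{\log\log n-\log\log\log n+1+o(1)}.
$$

For real and complex numbers we show that the order of magnitude is the same.
This follows from a bound on the additive energies of sets of small
multiplicative rank, whose proof does not use the subspace theorem. The same
bound implies that every large set $A$ of complex numbers has at least
$|A|^{c\log k/\log\log k}$ sums or products of $k$ elements.

The proofs view numbers as words and slice them one coordinate at a time,
in the rational case by an induction similar in form to an argument of
Weinstein from zero-error broadcasting.
\end{abstract}

\section{Introduction}
Let $A$ be a finite set of complex numbers. Denote by $\Sigma(A)$ the set of
sums of subsets of $A$, and by $\Pi(A)$ the set of products of subsets of $A$,
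where the empty sum is $0$ and the empty product is $1$. The first set has
polynomial size for $A=\{1,2,\ldots,n\}$, and the second has polynomial size
for $A=\{2,4,\ldots,2^n\}$. We are interested in how small they can be
simultaneously. For an infinite set $R\subseteq\CC$ define
$$
g_R(n)=\min\{|\Sigma(A)|+|\Pi(A)| : A\subset R,\ |A|=n\}.
$$
Erd\H{o}s and Szemer\'edi \cite{ES} introduced this problem for the positive
integers $\NN$, in the paper that started the study of sum-product phenomena.

A related question in the same paper fixes the number of terms. Let $kA$ and
$A^{(k)}$ be the sets of sums and of products of $k$ elements of $A$, with
repetitions allowed. How large must $\max\{|kA|,|A^{(k)}|\}$ be? We approach
both questions through the following two parameters.

\begin{definition}
The \emph{rank} of a finite set $A\subset\CC^*$ is the torsion-free rank of
the multiplicative group it generates. The set is \emph{independent} if its
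rank is $|A|$.
\end{definition}

\begin{definition}
The \emph{energy} $E_h(A)$ is the number of solutions of
\begin{equation}\label{e-sol}
a_1+\cdots+a_h=a_{h+1}+\cdots+a_{2h},\qquad a_1,\ldots,a_{2h}\in A.
\end{equation}
\end{definition}

\subsection{Initial Observations}
A set with few subset products has a large subset of small rank. This follows
from a standard deletion--contraction argument, familiar from the count of
lattice points in zonotopes.

\begin{prop}\label{p-ind}
For a finite set $A\subset\CC^*$, $|\Pi(A)|$ is at least the number of
independent subsets of $A$.
\end{prop}

\begin{proof}
Tensor the group generated by $A$ with $\QQ$. It then suffices to show that a
list $w_1,\ldots,w_n$ of rational vectors has at least as many subset sums as
linearly independent sublists. This is clear for $n=0$, and a zero vector can
be dropped, so assume $w_n\ne0$. Let $S$ be the set of subset sums of
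$w_1,\ldots,w_{n-1}$. By induction, $|S|$ is at least the number of independent
sublists that omit $w_n$. Every line parallel to $w_n$ that meets $S$ contains
a point of $(S+w_n)\setminus S$. These lines are the subset sums of
$w_1,\ldots,w_{n-1}$ modulo $\QQ w_n$. By induction again, their number is at
least the number of independent sublists that contain $w_n$.
\end{proof}

\begin{coro}\label{c-rank}
Let $A\subset\CC$ have $n\ge3$ elements and let $m\ge1$ be an integer. Either
$|\Pi(A)|\ge(\frac{n}{3m})^m$, or $A\setminus\{0\}$ has a subset of size at
least $n/3$ and rank less than $m$.
\end{coro}

\begin{proof}
Suppose there is no such subset. Given an independent set of size $j<m$, the
elements of $A\setminus\{0\}$ that do not increase its rank form a set of rank
$j$, so there are fewer than $n/3$ of them. As $|A\setminus\{0\}|\ge2n/3$, the
independent set can be extended in at least $n/3$ ways. Hence there are at
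least $(n/3)^m/m!$ independent sets of size $m$.
\end{proof}

It remains to understand why a set of small rank has many sums. One way is to
bound its energy.

\begin{prop}\label{p-cs}
Every nonempty finite set $A\subset\CC$ satisfies $|hA|\ge|A|^{2h}/E_h(A)$. If
$|A|\ge h$, then also $|\Sigma(A)|\ge(|A|-h)^{2h}/E_h(A)$.
\end{prop}

\begin{proof}
Group the $h$-tuples of elements of $A$ by their sum and apply the
Cauchy--Schwarz inequality. For the second claim, use only tuples with distinct
entries.
\end{proof}

\subsection{Previous Results}
Erd\H{o}s and Szemer\'edi showed that
$\log g_\NN(n)=O((\log n)^2/\log\log n)$, using integers composed of small
primes, and conjectured that $g_\NN(n)$ grows faster than every polynomial.
Chang proved the conjecture in a strong form. With an improvement of the
constant that she credits to Ruzsa, her result reads as follows.

\begin{theo}[\cite{Chang}]\label{t-chang}
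$$
\Big(\frac12-o(1)\Big)\frac{(\log n)^2}{\log\log n}\le\log g_\NN(n)\le
(1+o(1))\frac{(\log n)^2}{\log\log n}.
$$
\end{theo}

We are not aware of a later improvement of either constant. The lower bound
rests on Chang's estimate $E_h(A)\le(2h^2-h)^{mh}|A|^h$ for sets of positive
integers of rank $m$, which is proved using prime factorization. For complex
numbers the usual substitute is the quantitative subspace theorem. The bound of
Amoroso and Viada \cite{AV} allows $\exp(O(h^4(h+m)\log h))$ non-degenerate
solutions, up to scaling, of an equation with $2h$ terms in a group of rank
$m$. This is too large for the present problem, where $h$ and $m$ are both
$(\log n)^{1-o(1)}$.

As for the second question, Bourgain and Chang \cite{BC} proved that sets of
integers satisfy $\max\{|kA|,|A^{(k)}|\}\ge|A|^{b(k)}$ with $b(k)\to\infty$,
and P\'alv\"olgyi and Zhelezov \cite{PZ} obtained $b(k)=c\log k/\log\log k$.
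Mudgal \cite{Mu} showed that an unbounded exponent holds for real numbers as
well, by combining the subspace theorem with the weak polynomial
Freiman--Ruzsa theorem \cite{GGMT}. The exponent obtained in this way is a
small power of $\log k$. In the other direction, Bloom, Sawin, Schildkraut and
Zhelezov \cite{BSSZ} constructed arbitrarily large sets of real numbers with
$\max\{|kA|,|A^{(k)}|\}\le|A|^{C\log k/\log\log k}$.

A related induction appears in a different area. In his study of zero-error
broadcasting, Weinstein \cite{W} considers a family
$\mathcal G\subseteq[k]^n$ that is closed under replacing a letter larger than
$d$ by any letter, and proves that
$|\mathcal G|\le|\mathcal G\cap[d]^n|^{\log_d k}$. He slices the family by the
letter in one coordinate and applies the same power inequality to each slice.
The closure property compares the slices with one another, and this allows the
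bounds to be added up with no loss in the exponent. We borrow this scheme for
Theorem \ref{t-power},
though not the inequality itself. Our words are vectors of valuations, and the
comparison is that a slice has fewer subset sums available to it the more
slices lie below it.

\subsection{Our Results}
All logarithms are natural unless a base is indicated, and $p_1<p_2<\cdots$ are
the primes. Our first result closes the gap in Theorem \ref{t-chang} and gives
two further terms.

\begin{theo}\label{t-main}
For each $R\in\{\NN,\ZZ,\QQ\}$,
$$
\log g_R(n)=\frac{(\log n)^2}{\log\log n-\log\log\log n+1+o(1)}.
$$
\end{theo}

The lower bound comes from the following power inequality.

\begin{theo}\label{t-power}
Let $m\ge1$ and let $A\subset\QQ^*$ be a finite set of rank at most $m$. For
every $s>0$,
$$
|A|\le\Big(2+\frac{mp_m}{s}\Big)\,|\Sigma(A)|^s\,
\prod_{i=1}^m\frac1{1-p_i^{-s}}.
$$
\end{theo}

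Up to the first factor, the right hand side is Rankin's bound for the number of
integers up to $|\Sigma(A)|$ composed of the first $m$ primes. This explains
why sets of such smooth numbers are nearly extremal.

Valuations do not distinguish between algebraic units, so for complex numbers
we also slice by archimedean absolute values. This extends Chang's energy
estimate to $\CC$.

\begin{theo}\label{t-energy}
There is an absolute constant $C$ such that for every finite set
$A\subset\CC^*$ of rank at most $m$ and every $h\ge2$,
$$
E_h(A)\le\big(h^{C(m+1)}|A|\big)^h.
$$
\end{theo}

\begin{coro}\label{c-complex}
For $R\in\{\RR,\CC\}$, $\log g_R(n)=\Theta\big((\log n)^2/\log\log n\big)$.
\end{coro}

\begin{coro}\label{c-many}
There is an absolute constant $c>0$ such that for every $k\ge8$ and every
finite set $A\subset\CC$ that is large enough in terms of $k$,
$$
\max\{|kA|,|A^{(k)}|\}\ge|A|^{c\log k/\log\log k}.
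$$
\end{coro}

By the construction in \cite{BSSZ}, the last exponent is optimal up to the value
of $c$. We do not determine the leading constant in Corollary \ref{c-complex}.

\subsection{Organization}
Section \ref{s-rational} treats the rational numbers (Theorems \ref{t-main} and
\ref{t-power}). Section \ref{s-complex} contains the proof of Theorem
\ref{t-energy}, and Section \ref{s-applications} derives Corollaries
\ref{c-complex} and \ref{c-many} from it. Some questions that remain are listed
in Section \ref{s-conclusions}. Appendix \ref{a-cited} states three known
theorems used in the complex case, and Appendix \ref{a-lemmas} proves the lemmas
of Section \ref{s-complex}.

\section{Rational numbers - smooth numbers are nearly extremal}
\label{s-rational}

For a finite set $A\subset\QQ^*$ and a prime $p$, the \emph{slices} of $A$ are
the nonempty classes $A_1,\ldots,A_t$ of elements with the same $p$-adic
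valuation. We list them so that their valuations satisfy $e_1<\cdots<e_t$, and
put $A_{t+1}=\emptyset$.

\begin{lemma}\label{l-slices}
For every $1\le j\le t+1$,
$$
|\Sigma(A)|\ge|\Sigma(A_j)|\prod_{i<j}\min\{p,|A_i|+1\}.
$$
\end{lemma}

\begin{proof}
The elements of $p^{-e_i}A_i$ have nonzero residues modulo $p$. By the
Cauchy--Davenport theorem, their subset sums cover at least
$\min\{p,|A_i|+1\}$ residues. Choose $R_i\subseteq\Sigma(A_i)$ of this size such
that the difference of any two distinct elements of $R_i$ has valuation exactly
$e_i$.

Consider the sums $r_1+\cdots+r_{j-1}+x$ with $r_i\in R_i$ and
$x\in\Sigma(A_j)$. They belong to $\Sigma(A)$, and we claim that they are
distinct. If two choices first differ in $r_i$, then the difference of their
sums has valuation $e_i$, since all later terms have larger valuation. If they
differ only in $x$, the claim is clear.
\end{proof}

\subsection{Proof of Theorem \ref{t-power}}
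Fix $s>0$ and put $Q=p_m$. Say that a set $P$ of primes \emph{separates} $A$ if
any two elements of $A$ with the same valuations at all primes of $P$ are equal
up to sign. We show by induction on $|P|$ that in this case
\begin{equation}\label{e-induction}
|A|\le c_P|\Sigma(A)|^s,\qquad
c_P=\Big(2+\frac{|P|Q}{s}\Big)\prod_{p\in P}\frac1{1-\min\{p,Q\}^{-s}}.
\end{equation}
If $P$ is empty then $|A|\le2$ and \eqref{e-induction} holds. Otherwise choose
$p\in P$, let $P'=P\setminus\{p\}$ and $q=\min\{p,Q\}$, and slice $A$ by $p$.
Each slice is separated by $P'$. Call a slice \emph{large} if it has at least
$Q$ elements.

By Lemma \ref{l-slices}, a large slice that is preceded by exactly $j$ large
slices has at most $q^{-j}|\Sigma(A)|$ subset sums. By the induction hypothesis,
the total size of the large slices is at most
$$
\sum_{j\ge0}c_{P'}\big(q^{-j}|\Sigma(A)|\big)^s
=\frac{c_{P'}}{1-q^{-s}}|\Sigma(A)|^s.
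$$
The same lemma with $j=t+1$ gives $2^t\le|\Sigma(A)|$. Hence the total size of
the other slices is at most $Q\log_2|\Sigma(A)|\le\frac Qs|\Sigma(A)|^s$. Since
$c_{P'}/(1-q^{-s})+Q/s\le c_P$, this proves \eqref{e-induction}.

Now suppose $A$ has rank at most $m$. The $p$-adic valuations, viewed as
homomorphisms on the group generated by $A$, span a space of dimension at most
$m$. Let $P$ be a set of $m$ primes whose valuations span this space. Two
elements of $A$ that agree at $P$ agree at all primes, so $P$ separates $A$.
The $i$-th smallest prime $p\in P$ satisfies $\min\{p,Q\}\ge p_i$, and the
theorem follows from \eqref{e-induction}. \qed

\subsection{Proof of Theorem \ref{t-main}}
Put $L=\log n$ and $\Lambda=\log L-\log\log L+1$. Fix $\varepsilon>0$ and let
$n$ be large. As $g_\QQ\le g_\ZZ\le g_\NN$, it suffices to bound $g_\QQ$ from
below and $g_\NN$ from above.

Both bounds use parameters $m\sim L/\log L$ and $T\sim mL$. Chebyshev's
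estimates give $\frac1m\sum_{i\le m}\log\log p_i=\log\log m+o(1)$, and
$\log\log m=\log\log L+o(1)$. Therefore, for any such parameters,
\begin{equation}\label{e-volume}
\prod_{i=1}^m\frac{eT}{m\log p_i}=\exp\big(m(\Lambda+o(1))\big).
\end{equation}

\begin{proof}[Lower bound]
Let $T=L^2/(\Lambda+\varepsilon)$, and suppose that a set $A$ of $n$ rational
numbers satisfies $|\Sigma(A)|,|\Pi(A)|\le e^T$. Define
$$
m=\Big\lceil\frac{T}{L-2\log L}\Big\rceil=\frac{L}{\Lambda+\varepsilon}+O(1).
$$
As $3m<L^2$, we have $(\frac n{3m})^m>e^T$. By Corollary \ref{c-rank}, there is
a set $A'\subseteq A\setminus\{0\}$ of size at least $n/3$ and rank less than
$m$. Apply Theorem \ref{t-power} to $A'$ with $s=m/T$. Using
$1-p^{-s}\ge p^{-s}s\log p$, we get
$$
\frac n3\le(2+p_mT)\,p_m^{sm}\prod_{i=1}^m\frac{eT}{m\log p_i}.
$$
The first two factors are $e^{o(m)}$, because $s\log p_m\to0$. Thus by
\eqref{e-volume},
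$$
L-\log3\le m(\Lambda+o(1))=L-(\varepsilon+o(1))\frac L\Lambda,
$$
which is impossible. Hence $\log g_\QQ(n)\ge L^2/(\Lambda+\varepsilon)$.
\end{proof}

\begin{proof}[Upper bound]
We use the construction of \cite{ES}, with exponent vectors ranging over a
simplex. Let $m=\lceil L/(\Lambda-\varepsilon)\rceil$ and $T=mL$. The integers
$p_1^{x_1}\cdots p_m^{x_m}\le e^T$ correspond to the lattice points of the
simplex $x_i\ge0$, $\sum x_i\log p_i\le T$. Rounding down the coordinates of a
point of the simplex gives such a lattice point. Their number is therefore at
least the volume, which by Stirling's formula and \eqref{e-volume} is
$$
\frac{T^m}{m!\prod_{i\le m}\log p_i}=\exp\big(m(\Lambda+o(1))\big)\ge n.
$$
Let $A$ consist of $n$ of these integers. Then $|\Sigma(A)|\le ne^T+1$. Every
exponent $x_i$ is at most $2T$, so $|\Pi(A)|\le(2nT+1)^m$. It follows that
$$
\log g_\NN(n)\le mL+O(L+m\log L)=\frac{L^2}{\Lambda-\varepsilon}+O(L)
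\le\frac{L^2}{\Lambda-2\varepsilon}.\qedhere
$$
\end{proof}

\section{Complex numbers - slicing at the infinite places}
\label{s-complex}

Fix $h\ge2$ and write $\|A\|=E_h(A)^{1/(2h)}$. The additive group generated by
$A$ is isomorphic to some $\ZZ^d$, and $\|A\|$ is the $L^{2h}$ norm of the
Fourier transform of the indicator of $A$ on the dual torus. By the triangle
and Cauchy--Schwarz inequalities, every partition of $A$ into $t$ parts
satisfies
\begin{equation}\label{e-triangle}
\|A\|^2\le t\sum_{i=1}^t\|A_i\|^2.
\end{equation}

For a number field $K$, let $\EE_\sigma$ denote the average over all embeddings
$\sigma:K\to\CC$. For $\alpha\in K^*$ define
$$
\ell_\sigma(\alpha)=\log|\sigma\alpha|,\qquad
\ell(\alpha)=\EE_\sigma|\ell_\sigma(\alpha)|,\qquad
\tau(\alpha)=\EE_\sigma\frac{\sigma\alpha}{|\sigma\alpha|}.
$$
The last two quantities are averages over the conjugates of $\alpha$, so they do
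not depend on $K$.

We use three lemmas, which are proved in Appendix \ref{a-lemmas}. The first says
that the cost of slicing by one coordinate does not depend on the number of
slices. The second says that $O(m)$ coordinates suffice. The third handles the
sets that are left at the end.

\begin{lemma}\label{l-step}
Let $|\cdot|_v$ be an absolute value on $K$, let $A\subset K^*$ be finite and
let $0<\eta\le1$. Define
$A_j=\{a\in A: j\eta\le\log|a|_v<(j+1)\eta\}$. Then
$$
\|A\|^2\le\frac{4h^3}{\eta}\sum_{j\in\ZZ}\|A_j\|^2.
$$
\end{lemma}

\begin{lemma}\label{l-places}
Let $\Gamma\subset K^*$ be a finitely generated group of rank at most $m$. There
is a set $S$ of at most $4(m+1)$ embeddings such that
$\ell(\alpha)\le3\max_{\sigma\in S}|\ell_\sigma(\alpha)|$ for every
$\alpha\in\Gamma$.
\end{lemma}

\begin{lemma}\label{l-equi}
Let $0<\delta\le1/2$ and let $\alpha$ be an algebraic unit with
$\ell(\alpha)\le10^{-7}\delta^9$. Then either $|\tau(\alpha)|\le\delta$, or
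$\alpha$ is a root of unity of order at most $2/\delta^2$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{t-energy}]
We first pass to a number field. Let $\Delta$ be the product of all elements of
$A$ and all differences of distinct elements of $A$. By the Nullstellensatz, the
quotient of the ring $\QQ[A,1/\Delta]$ by a maximal ideal is a number field $K$.
The elements of $A$ have distinct nonzero images in $K$. Passing to these images
does not increase the rank and does not decrease the energy, so we may assume
that $A\subset K^*$.

Let $\Gamma$ be the group generated by $A$, and put
$$
\delta=\frac1{4h},\qquad \eta=\frac{10^{-7}\delta^9}{3}.
$$
The valuations $\ord_{\mathfrak p}$ at the prime ideals of $K$, restricted to
$\Gamma$, span a space of dimension at most $m$. Choose at most $m$ of them that
span it, and choose $S$ by Lemma \ref{l-places}. This gives at most $5m+4$
absolute values, of the forms $e^{-\ord_{\mathfrak p}(a)}$ and $|\sigma a|$.
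Slice $A$ by the first of them as in Lemma \ref{l-step}, then slice each part by
the second, and so on. We obtain a partition of $A$ into \emph{cells} $X$ such
that
\begin{equation}\label{e-cells}
\|A\|^2\le\Big(\frac{4h^3}{\eta}\Big)^{5m+4}\sum_X\|X\|^2.
\end{equation}
If $a$ and $b$ lie in the same cell, then the chosen valuations vanish on $a/b$,
and hence all valuations do. Thus $a/b$ is a unit. Moreover
$\ell(a/b)\le3\eta$, by the choice of $S$.

Join two distinct elements of a cell if their ratio is a root of unity of order
at most $2/\delta^2=32h^2$. All degrees in this graph are less than
$(32h^2)^2$, so it has a proper coloring with $2^{10}h^4$ colors. Let $B$ be a
color class. By Lemma \ref{l-equi}, $|\tau(a/b)|\le\delta$ for all distinct
$a,b\in B$.

We claim that in every solution of \eqref{e-sol} in $B$, the two sides are
permutations of each other. If not, collecting equal terms gives a relation
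$\sum_{j=1}^r c_jb_j=0$, where the $b_j\in B$ are distinct, the $c_j$ are
nonzero integers, and $\sum|c_j|\le2h$. Let $x_j=b_j/b_1$ and define
$$
W_\sigma=\sum_{j=1}^r c_j\frac{\sigma x_j}{|\sigma x_j|},\qquad
t_\sigma=\max_j|\ell_\sigma(x_j)|.
$$
Since $\tau(x_1)=1$ and $|\tau(x_j)|\le\delta$ for $j>1$,
$$
|\EE_\sigma W_\sigma|\ge|c_1|-2h\delta\ge\frac12.
$$
On the other hand $\sum c_j\,\sigma x_j=0$, and dividing $\sigma x_j$ by its
modulus moves it by at most $e^{t_\sigma}-1$. Hence
$|W_\sigma|\le2h\min\{1,e^{t_\sigma}-1\}\le4ht_\sigma$. As
$\EE_\sigma t_\sigma\le\sum_j\ell(x_j)\le6h\eta$, we get
$|\EE_\sigma W_\sigma|\le24h^2\eta<1/2$. This contradiction proves the claim.

It follows that $E_h(B)\le h!\,|B|^h$, so $\|B\|^2\le h|B|$. By
\eqref{e-triangle}, every cell satisfies $\|X\|^2\le2^{10}h^5|X|$. Substituting
in \eqref{e-cells},
$$
E_h(A)^{1/h}\le\Big(\frac{4h^3}{\eta}\Big)^{5m+4}2^{10}h^5|A|.
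$$
Since $1/\eta=O(h^9)$ and $h\ge2$, this is at most $h^{C(m+1)}|A|$ for an
absolute constant $C$.
\end{proof}

\begin{remark}
The exponent of $h$ must grow linearly with $m$. The set
$A=\{p_1^{x_1}\cdots p_m^{x_m}:0\le x_i<h\}$ has $h^m$ elements and satisfies
$|hA|\le h(p_1\cdots p_m)^h$. By Proposition \ref{p-cs},
$E_h(A)^{1/h}\ge h^m|A|/(2p_1\cdots p_m)$.
\end{remark}

\section{Many sums or many products - the order of the exponent}
\label{s-applications}

In this section $C$ is the constant of Theorem \ref{t-energy}. Both proofs find
a large subset of small rank and apply that theorem to it.

\subsection{Proof of Corollary \ref{c-complex}}
As $g_\CC\le g_\RR\le g_\NN$, only a lower bound on $g_\CC$ is needed. Let
$A\subset\CC$ have $n$ elements, where $n$ is large, and put
$$
L=\log n,\qquad h=\lfloor L\rfloor,\qquad
m=\Big\lfloor\frac{L}{4C\log L}\Big\rfloor.
$$
Apply Corollary \ref{c-rank}. In the first case,
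$\log|\Pi(A)|\ge(1-o(1))L^2/(4C\log L)$. In the second case there is a subset
$A'$ of size at least $n/3$ and rank at most $m-1$. Theorem \ref{t-energy} gives
$E_h(A')\le(h^{Cm}n)^h\le n^{5h/4}$, so by Proposition \ref{p-cs},
$$
|\Sigma(A)|\ge\frac{(n/4)^{2h}}{n^{5h/4}}\ge n^{h/2}.
$$
This is more than is required. \qed

\subsection{Proof of Corollary \ref{c-many}}
The passage from few products to small rank is the usual one, see
\cite{BC,PZ,Mu}. We may assume that $0\notin A$, at the cost of decreasing $c$.
Let $n=|A|$, $h=\lfloor\log_2k\rfloor\ge3$ and $b=c'h/\log h$, where
$0<c'\le1/2$ is an absolute constant chosen below. It suffices to show that if
$|A^{(k)}|\le n^b$ then $|kA|\ge n^b$.

Put $M=n^{b/h}$. Since $|A^{(2^h)}|\le n^b$, there is $0\le j<h$ for which
$B=A^{(2^j)}$ satisfies $|BB|\le M|B|$. The group generated by $A$ is isomorphic
to $\ZZ^r\times\ZZ/N\ZZ$ for some $r$ and $N$, as its torsion subgroup is
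cyclic. Lift $B$ to a set $\widetilde B\subset\ZZ^{r+1}$ by taking the last
coordinate in $\{0,\ldots,N-1\}$. Each element of $BB$ has at most two preimages
in $\widetilde B+\widetilde B$, so $|\widetilde B+\widetilde B|\le2M|B|$. By
Theorem \ref{t-pfr}, some $B'\subseteq B$ with $|B'|\ge(2M)^{-C_1}|B|$ lies in a
coset of a multiplicative group $H$ of rank at most $C_1\log(2M)$.

Suppose $A$ meets $t$ cosets of $H$. As $B$ contains a dilate of $A$,
$$
t|B'|\le|AB'|\le|BB|\le M|B|,
$$
and so $t\le(2M)^{C_1+1}$. Hence there is a subset $A'\subseteq A$ of size at
least $n(2M)^{-C_1-1}$ and rank at most $C_1\log(2M)+1$. By Proposition
\ref{p-cs} and Theorem \ref{t-energy},
$$
|kA|\ge|hA'|\ge\Big(|A'|\,h^{-C(C_1\log(2M)+2)}\Big)^h
\ge\Big(n\,(2M)^{-C_2\log h}\Big)^h
$$
for an absolute constant $C_2\ge1$. Choose $c'=1/(4C_2)$. Then
$M^{C_2\log h}=n^{1/4}$, and $2^{C_2\log h}\le n^{1/4}$ once $n$ is large in
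terms of $k$. Therefore $|kA|\ge n^{h/2}\ge n^b$. \qed

\section{Conclusions and open problems}
\label{s-conclusions}
For rational numbers, slicing by valuations matches the smooth number
construction closely enough to give three terms of the answer. For complex
numbers we lose a fixed power of $h$ in each of $O(m)$ coordinates. This
preserves the order of the exponents, but not their leading constants. The
following questions remain.

\begin{itemize}
\item Is $\log g_\CC(n)\sim(\log n)^2/\log\log n$? In view of \cite{BSSZ},
number fields of large degree may give a smaller constant than the integers.

\item Can the factor $h^{C(m+1)}$ in Theorem \ref{t-energy} be replaced by
$(Ch)^mh^C$? By the remark following its proof, the power $h^m$ could not be
reduced.

\item Theorem \ref{t-energy} counts all solutions of \eqref{e-sol} in a finite
set, including the degenerate ones. Can slicing also improve the known bounds
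on the number of non-degenerate solutions in a whole group of rank $m$?
\end{itemize}

\appendix
\section{Known theorems used in Sections \ref{s-complex} and
\ref{s-applications}}
\label{a-cited}

The first statement is the sparsification theorem of Batson, Spielman and
Srivastava with parameter $d=4$, written for a space of functions.

\begin{theo}[\cite{BSS}]\label{t-bss}
Let $U$ be an $r$-dimensional space of real functions on a finite probability
space. There are weights $s_\sigma\ge0$ on the points of the space, at most $4r$
of them nonzero, such that every $f\in U$ satisfies
$$
\EE f^2\le\sum_\sigma s_\sigma f(\sigma)^2\le9\,\EE f^2.
$$
\end{theo}

\begin{theo}[Blanksby and Montgomery \cite{BM}]\label{t-bm}
If a nonzero algebraic integer with conjugates $z_1,\ldots,z_d$ is not a root of
unity, then
$$
\prod_{i=1}^d\max\{1,|z_i|\}\ge1+\frac1{52d\log(6d)}.
$$
\end{theo}

\begin{theo}[Gowers, Green, Manners and Tao \cite{GGMT}]\label{t-pfr}
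There is an absolute constant $C_1$ with the following property. If
$X\subset\ZZ^d$ is finite and nonempty, $M\ge2$ and $|X+X|\le M|X|$, then $X$
has a subset of size at least $M^{-C_1}|X|$ whose affine span has dimension at
most $C_1\log M$.
\end{theo}

\section{Proofs of Lemmas \ref{l-step}, \ref{l-places} and \ref{l-equi}}
\label{a-lemmas}

\begin{proof}[Proof of Lemma \ref{l-step}]
We adapt the argument that Chang \cite{Chang} uses for $p$-adic valuations. Let
$t=\lceil\log(2h)/\eta\rceil+1$, so that $t\le2h/\eta$. Split $A$ into $t$ parts
according to the residue of the index $j$ modulo $t$, and let
$B=\bigcup_{j\in J}A_j$ be a nonempty part.

Consider a solution of \eqref{e-sol} in $B$. By the triangle inequality, the
largest of the $2h$ numbers $|a_i|_v$ is less than $2h$ times the second
largest. The indices of the slices containing these two terms differ by less
than $\log(2h)/\eta+1\le t$. They are congruent modulo $t$, so they are equal.

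Let $f$ and $f_j$ be the Fourier transforms of the indicators of $B$ and $A_j$.
By H\"older's inequality, the number of solutions in which two specified terms
lie in $A_j$ is at most
$$
\int|f_j|^2|f|^{2h-2}\le\|A_j\|^2\|B\|^{2h-2}.
$$
Summing over $j\in J$ and over the pairs of terms gives
$\|B\|^2\le\binom{2h}2\sum_{j\in J}\|A_j\|^2$. The lemma now follows from
\eqref{e-triangle}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l-places}]
As is customary in sampling arguments, we adjoin the constant function in order
to control the total weight. Let $U$ be the span of the constant function $1$
and the functions $\sigma\mapsto\ell_\sigma(\alpha)$ for $\alpha\in\Gamma$. Its
dimension is at most $m+1$. Take the weights of Theorem \ref{t-bss} and let $S$
be their support. The choice $f=1$ shows that $\sum s_\sigma\le9$. Hence every
$f\in U$ satisfies
$$
(\EE|f|)^2\le\EE f^2\le\sum_\sigma s_\sigma f(\sigma)^2
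\le9\max_{\sigma\in S}f(\sigma)^2.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Lemma \ref{l-equi}]
This is a weak quantitative form of the equidistribution of algebraic numbers of
small height \cite{Bilu}, and we use the standard discriminant argument.

If $\alpha$ is a root of unity of order $N$, then
$\tau(\alpha)=\mu(N)/\varphi(N)$, where $\mu$ and $\varphi$ are the functions of
M\"obius and Euler. In this case the lemma follows from
$\varphi(N)\ge\sqrt{N/2}$.

Otherwise write the conjugates of $\alpha$ as $z_i=e^{t_i}u_i$ for
$1\le i\le d$, with $t_i$ real and $|u_i|=1$. Let $\ell=\ell(\alpha)$. As
$\alpha$ is a unit, $\sum t_i=0$, so $\sum\max\{t_i,0\}=d\ell/2$. Theorem
\ref{t-bm} gives
$$
\ell\ge\frac1{52d^2\log(6d)}\ge\frac1{104d^3},
$$
and therefore $1/d\le\delta^3/40$.

Put $\beta=\delta^2/4$ and $r=1-\beta$. For $|w|=1$ we have
$|1-rw|^2=\beta^2+r|1-w|^2$. Thus for $t\ge0$,
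$$
|1-e^{-t}w|\le|1-w|+t\le r^{-1/2}|1-rw|\Big(1+\frac t\beta\Big).
$$
For $i\ne j$, factor out of $z_i-z_j$ the term of larger modulus and apply this
inequality. Since $\frac12\log\frac1r\le\beta$, we obtain
\begin{eqnarray*}
\log|z_i-z_j|
&\le&\max\{t_i,t_j\}+\beta+\log|1-ru_i\bar u_j|+\frac{|t_i-t_j|}{\beta}\\
&\le&\log|1-ru_i\bar u_j|+\beta+\frac{2(|t_i|+|t_j|)}{\beta}.
\end{eqnarray*}
The discriminant of $\alpha$ is a nonzero integer, so summing over all ordered
pairs $i\ne j$ gives
$$
0\le\sum_{i\ne j}\log|1-ru_i\bar u_j|+d^2\Big(\beta+\frac{4\ell}{\beta}\Big).
$$
On the other hand, expanding the logarithm in a power series,
$$
\sum_{i,j}\log|1-ru_i\bar u_j|
=-\sum_{q\ge1}\frac{r^q}{q}\Big|\sum_iu_i^q\Big|^2\le-rd^2|\tau(\alpha)|^2,
$$
and the terms with $i=j$ contribute $d\log\beta$ to this sum. Combining the last
two inequalities and using $\log(1/\beta)\le4/\delta$,
$$
r|\tau(\alpha)|^2\le\beta+\frac{4\ell}{\beta}+\frac{\log(1/\beta)}{d}
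\le\frac{\delta^2}4+16\cdot10^{-7}\delta^7+\frac{\delta^2}{10}
\le\frac{\delta^2}2.
$$
As $r\ge1/2$, this gives $|\tau(\alpha)|\le\delta$.
\end{proof}

\end{document}
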